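\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\cO}{\mathcal O}

\begin{document}

\title[Quantum groups of type $SU(N)$]{Compact quantum groups with the representation theory of $SU(N)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $N\geq2$ we determine the $N\times N$ compact quantum groups having the fusion rules of $SU(N)$. This answers a question of Woronowicz, up to the description of the finite groups of central type. The Kac case, which was open, follows from a general result: any unitary fiber functor on the representations of a compact Lie group is built from a torus and a finite group. We also show that in larger matrix size, equiangular lines produce new quantum groups with the fusion rules of $SU(3)$.
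\end{abstract}

\maketitle

We work with compact matrix quantum groups $(G,u)$ in the sense of Woronowicz \cite{wo1}, and we identify two of them when their Hopf $*$-algebras of coefficients $\cO(G)$ are isomorphic. We say that $(G,u)$ is \emph{of type $SU(N)$} if its fusion semiring is isomorphic to that of $SU(N)$, with $u$ corresponding to the standard representation. We denote by $n$ the size of $u$.

Banica \cite{ban} proved that the quantum groups of type $SU(2)$ are the free orthogonal ones, $A_o(F)$. For arbitrary $N$, Woronowicz \cite{wo2} asked for the quantum groups of type $SU(N)$ whose irreducible representations have the classical dimensions. As we will see, this condition amounts to $n=N$.

By Kazhdan--Wenzl \cite{kwe} and Jordans \cite{jor}, if $G$ is of type $SU(N)$, then $\Rep G$ is unitarily equivalent to $\Rep SU_q(N)$ for some $q\in(0,1]$, with the associator multiplied by a 3-cocycle on the grading group $\mathbb Z/N$. Woronowicz's question therefore splits in two.

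\medskip

{\bf The non-Kac case.} This is the case $q<1$, solved by Neshveyev and Yamashita \cite{nya}. The solutions are the twisted versions $SU_q^\tau(N)$ of $SU_q(N)$ and their deformations by 2-cocycles $\theta$ on the dual of the maximal torus. We denote them by $SU_q^{\tau,\theta}(N)$.

\medskip

{\bf The Kac case.} This is the case $q=1$. It has been studied for $N\leq3$, by Wassermann \cite{wa3} and Ohn \cite{ohn} among others, and was open in general. It is pointed out in \cite{nya} that any answer has to involve the finite subgroups of central type of $SU(N)$. We will show that finite groups and tori are all that is needed.

Let $K$ be a compact Lie group, not necessarily connected. A \emph{unitary twist} of $K$ is a unitary tensor structure on the forgetful functor of $\Rep K$. That is, it is a natural family of unitaries $J_{X,Y}$ on the spaces $X\otimes Y$, trivial when $X$ or $Y$ is trivial, such that
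$$J_{X\otimes Y,Z}(J_{X,Y}\otimes1)=J_{X,Y\otimes Z}(1\otimes J_{Y,Z}).$$
Two twists are equivalent if the tensor functors are isomorphic. By \cite{wo2}, $J$ defines a compact quantum group $K_J$ with the same representation category as $K$. We set
$$R_{X,Y}=(J_{Y,X})_{21}^{-1}J_{X,Y}.$$
These operators are the matrices of a bilinear form $R$ on the space of coefficients of $K$, and $J$ is called \emph{minimal} if $R$ is nondegenerate.

A twist of a closed subgroup gives a twist of $K$, and there are two basic examples:
\begin{enumerate}
\item Let $T\subset K$ be a torus, and $r$ a real alternating form on $\widehat T\otimes\mathbb R$. We let $J_r$ act by $e^{i\pi r(\mu,\nu)}$ on the product of the weight spaces $X_\mu\otimes Y_\nu$.

\item Let $\Gamma\subset K$ be a finite subgroup of central type, that is, equipped with an irreducible projective representation of dimension $|\Gamma|^{1/2}$. This defines a minimal unitary twist $J_\Gamma$ of $\Gamma$, and all minimal unitary twists of finite groups arise in this way \cite{wa2}, \cite{mov}.
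\end{enumerate}
If $\Gamma$ normalizes $T$ and preserves $r$, then $J_r$ commutes with the action of $\Gamma$ on $X\otimes Y$, so $J_rJ_\Gamma$ is a twist. We call such twists \emph{elementary}.

Now let $K=U(N)$, with standard representation $V$. We call $J$ \emph{admissible} if $R_{\det,V}\in\End(V)$ is a scalar. In this case $SU(N)_J$ denotes the quantum subgroup of $U(N)_J$ defined by $D=1$, where $D$ is the one-dimensional representation corresponding to $\det$.

\begin{theorem}
Let $N\geq2$. The $N\times N$ compact quantum groups of type $SU(N)$ are exactly the following:
\begin{enumerate}
\item The quantum groups $SU_q^{\tau,\theta}(N)$, with $0<q<1$.

\item The quantum groups $SU(N)_J$, with $J=J_rJ_\Gamma$ an admissible elementary twist of $U(N)$.
\end{enumerate}
\end{theorem}

The new part is the Kac case. It comes from the following result, in which twists of algebraic groups are defined as above, without unitarity.

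\begin{theorem}
\begin{enumerate}
\item If a complex reductive group has a minimal twist, then its identity component is a torus.

\item For any compact Lie group $K$, every unitary fiber functor on $\Rep K$ is unitarily isomorphic to the one given by an elementary twist.
\end{enumerate}
\end{theorem}

Part (1) answers Question 7.2 of Etingof and Gelaki \cite{ege}. The closest result is that of Gelaki \cite{ge3}, who proved it for the twists lying in a regular family through the trivial twist, and who also parametrized the twists of the groups whose identity component is a torus. The case $n>N$ is discussed at the end of the paper, in Theorem 3.

The idea of the proof is to reduce the twist modulo a large prime. Over a finite field, a pigeonhole argument shows that any twist of $GL_N$ lives on a finite group scheme, and we then prove a Jordan type theorem for the group schemes which occur.

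\medskip

We begin with some general facts, valid over an algebraically closed field $k$ of any characteristic. Let $L$ be an affine group scheme of finite type. Fiber functors on $\Rep L$ are exact, faithful and monoidal, but are not assumed to be symmetric. Those which preserve dimensions are, up to isomorphism, the ones given by twists. Indeed, an exact functor is given by an injective comodule, so it is determined by the dimensions of its values on the simple objects. This also holds for $GL_N$ over an arbitrary field.

A twist $J$ is the matrix of $\sigma^{-1}$, for a Hopf 2-cocycle $\sigma$ on $\cO(L)$. On the space $\cO(L)$ we have two new products, in Sweedler notation:
$$a\circ b=\sigma(a_1,b_1)\,a_2b_2\,\sigma^{-1}(a_3,b_3),\qquad a\cdot b=\sigma(a_1,b_1)\,a_2b_2.$$
The first one gives a Hopf algebra $B$, which is cotriangular with respect to $R(a,b)=\sigma(b_1,a_1)\sigma^{-1}(a_2,b_2)$. The second one gives an algebra $A$, which is a Galois object over $B$ on the left and over $\cO(L)$ on the right \cite{sch}. In particular $L$ acts on $A$, with $A^L=k$. By the structure theorem for Hopf modules, $A$ has no nonzero proper right ideal which is stable under one of the two coactions.

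For $X\in\Rep L$, let $\mathcal A(X)\subset\End(X)$ be the span of the slices $(id\otimes\phi)R_{X,Y}$, over all $Y$ and all linear forms $\phi$. The map $b\mapsto R(\,\cdot\,,b)$ is an antihomomorphism from $B$ to $B^*$, so $\mathcal A(X)$ is an algebra. If $L\subset GL(V)$, it is generated by the slices with $Y=V,V^*$. Replacing $J$ by an equivalent twist conjugates $\mathcal A(X)$.

\begin{lemma}
Any fiber functor $F$ on $\Rep L$ satisfies $\dim F(X)\geq\dim X$.
\end{lemma}

\begin{proof}
Let $d=\dim X$. The composition factors of $X^{\otimes m}$ as a $GL(X)$-module have dimension at most $(m+1)^{d^2}$, because they occur in the polynomials of degree $m$ on $\End(X)$. So the $L$-module $X^{\otimes m}$ has length at least $d^m(m+1)^{-d^2}$. This is a lower bound for $(\dim F(X))^m$, and we let $m\to\infty$.
\end{proof}

The next two lemmas are essentially known for compact groups \cite{wa2}, over $\mathbb C$ \cite{ege}, \cite{ge1}, and for finite group schemes \cite{ge2}. We need them in all characteristics, so we give the proofs.

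\begin{lemma}
Any twist of $L$ is equivalent to one coming from a minimal twist of a closed subgroup scheme $H$, called its support. After this equivalence, the subspaces of $X$ invariant under $\mathcal A(X)$ are exactly the $H$-submodules. For a unitary twist of a compact Lie group, $H$ can be taken to be a compact subgroup, and the equivalence to be unitary.
\end{lemma}

\begin{proof}
Since $R_{21}=R^{-1}$, the left and right kernels of $R$ coincide. They form a Hopf ideal $I\subset B$, and $R$ descends to a nondegenerate form on $B/I$. Thus the category $\mathcal D$ of finite dimensional $B/I$-comodules is symmetric, the functor $\Rep L\to\mathcal D$ is symmetric, and any object of $\mathcal D$ is a subquotient of an object in the image.

We now use an argument of Bezrukavnikov \cite{bez}. Let $S$ be the quotient by a maximal ideal of the commutative algebra $\cO(L)$, viewed in $\operatorname{Ind}\mathcal D$. For $X\in\Rep L$, the $S$-module $X\otimes S$ is free of finite rank. Since $S$ is a simple $S$-module, so are its subquotients. Hence $X\mapsto\Hom(1,X\otimes S)$ is a symmetric fiber functor on $\mathcal D$, over the field $\Hom(1,S)$. By \cite[6.20]{del} there is also one over $k$. It follows that $\Rep L\to\mathcal D$ is the restriction functor to a closed subgroup scheme $H$.

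The forgetful functor of the category of $B/I$-comodules is now a fiber functor on $\Rep H$. It preserves the dimensions of the restricted $L$-modules, hence those of their subquotients, by Lemma 1 and additivity. So it is a twist of $H$, with Hopf algebra $B/I$, and this twist is minimal. By nondegeneracy, $\mathcal A(X)$ is the image of $\cO(H)^*$ in $\End(X)$, which gives the second assertion.

In the unitary case $I$ is a $*$-ideal, so $\mathcal D$ is a symmetric $C^*$-tensor category, and we use the Doplicher--Roberts theorem \cite{dro} instead of \cite{del}.
\end{proof}

\begin{lemma}
If the twist is minimal, then the algebra $A$ is simple.
\end{lemma}

\begin{proof}
By commutativity of $\cO(L)$ we have $b\cdot a=R(a_1,b_1)\,a_2\cdot b_2$. Given $x\in B$, the Galois property provides $a^i,c^i\in A$ with $\sum_ia^i_1\otimes c^i\cdot a^i_2=x\otimes1$. Then
$$\sum_ic^i\cdot b\cdot a^i=R(x,b_1)\,b_2.$$
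The forms $R(x,\cdot\,)$ separate the points of $B$. So a two-sided ideal is stable under the coaction of $B$, and is therefore $0$ or $A$.
\end{proof}

We turn now to positive characteristic. The twists defined over finite fields have the following property.

\begin{proposition}
Let $k_0$ be a finite field, with algebraic closure $k$. The support over $k$ of any twist of $GL_N$ defined over $k_0$ is a finite group scheme.
\end{proposition}

\begin{proof}
Let $p$ be the characteristic, and let $V^{[r]}$ be the representation with coefficients $x_{ij}^{p^r}$. The operators $R_{V^{[r]},V}$ and $R_{V^{[r]},V^*}$ are matrices of size $N^2$ over $k_0$. So there are $r<s$ giving the same pair of matrices.

The coefficients of $V,V^*$ generate $B$, so $x_{ij}^{p^r}-x_{ij}^{p^s}$ lies in the kernel $I$ of $R$. Hence $V^{[r]}$ and $V^{[s]}$ are isomorphic in $\mathcal D=\Rep H$. In other words, for some $g\in GL_N(k)$ we have in $\cO(H)$:
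$$(x_{ij}^{p^s})=g\,(x_{ij}^{p^r})\,g^{-1}.$$
These relations lower the degree. Thus the algebra generated by the $x_{ij}$ in $\cO(H)$ is spanned by the monomials with all exponents less than $p^s$, and is finite dimensional. It contains $\det^{-1}$, since $\det$ is not a zero divisor, so it equals $\cO(H)$.
\end{proof}

The Jordan type theorem that we need is as follows.

\begin{proposition}
There are constants $p_N,j_N$ with the following property. Let $k$ be algebraically closed of characteristic $p>p_N$, and let $H\subset GL_N$ be a finite subgroup scheme having a minimal twist. If $V=k^N$ is a semisimple $H$-module, then every simple $H$-module has dimension at most $j_N$.
\end{proposition}

\begin{proof}
We take $p_N\geq N+2$, and proceed in four steps.

\medskip

{\em Step 1: a projective representation.} By Lemma 3 we have $A=\End(W)$, with $(\dim W)^2=\dim\cO(H)$. The action on $A$ gives a morphism $H\to PGL(W)$. Pulling back $GL(W)$, we get a central extension $\widetilde H$ of $H$ by $\mathbb G_m$, acting on $W$. A submodule $W'\subset W$ gives an $H$-stable right ideal $\Hom(W,W')\subset A$, so $W$ is simple. Its matrix coefficients are therefore linearly independent.

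The functions on $\widetilde H$ of weight one under $\mathbb G_m$ form a line bundle over the finite scheme $H$. So they form the space $\varphi\,\cO(H)$, for some invertible function $\varphi$. By comparing dimensions, we obtain:
$$(*)\qquad\text{the matrix coefficients of $W$ span $\varphi\,\cO(H)$.}$$

{\em Step 2: the Lie algebra $\mathfrak h=\Lie H$ is abelian.} For a Lie subalgebra $\mathfrak h\subset\mathfrak{gl}_N$, set
$$\mathfrak s=[\mathfrak h,\mathfrak h],\qquad\mathfrak n=\{x\in\mathfrak s\mid Tr(xy)=0,\ \forall y\in\mathfrak h\}.$$
In characteristic zero, Cartan's criterion shows that $\mathfrak n$ is the nilpotent radical $[\mathfrak h,\operatorname{rad}\mathfrak h]$. So any product of $N$ elements of $\mathfrak n$ vanishes. Moreover, if $\mathfrak n=0$, then $\mathfrak s$ is perfect, has nondegenerate Killing form, and satisfies $H^2(\mathfrak s,k)=0$. For fixed $N$ these assertions, for all $\mathfrak h$, form a first order sentence in the language of fields. By the Lefschetz principle they hold for $p>p_N$, if $p_N$ is large enough.

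In our case $\mathfrak s$ and $\mathfrak n$ are $H$-submodules of $\End(V)$, being defined by images and kernels of $H$-maps. For any simple submodule $V'\subset V$, the space $\mathfrak nV'$ is a submodule of $V'$. It is proper by nilpotency, hence zero. Thus $\mathfrak n=0$.

The preimage of $\mathfrak s$ in $\Lie\widetilde H$ is then a split central extension, and its derived algebra is an $H$-stable copy of $\mathfrak s$. In this copy, take bases $x_i,x^i$ which are dual for the Killing form, and let $c=\sum x_ix^i$ be the Casimir element. Its image in $\End(W)=A$ is $H$-invariant, so is a scalar $\lambda$. By $(*)$, the distribution $c-\lambda$ on $\widetilde H$ vanishes on $\varphi\,\cO(H)$. But if $f,g\in\cO(H)$ vanish at the identity, the Leibniz rule gives
$$(c-\lambda)(\varphi fg)=2\varphi(1)\sum_ix_i(f)\,x^i(g).$$
The differentials of $f,g$ are arbitrary elements of $\mathfrak h^*$, so this forces $\mathfrak s=0$.

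\medskip

{\em Step 3: the identity component $H^0$ is diagonalizable.} The unital subalgebra of $\End(V)$ generated by $\mathfrak h$ is commutative and $H$-stable. Since $p>N$, its nilradical is the kernel of the trace form, so is $H$-stable too. As in Step 2, it kills every simple submodule of $V$, hence is zero.

Thus $\mathfrak h$ contains no nonzero nilpotent matrix, and $H^0$ contains no copy of $\alpha_p$. By \cite[IV, \S3, 3.7]{dga}, it is diagonalizable. Its character group is a finite $p$-group.

\medskip

{\em Step 4: the group of points.} We have $H=H^0\rtimes\Gamma$, with $\Gamma=H(k)$. The group $\Gamma$ permutes the weights of $H^0$ in $V$. The kernel $\Gamma_1$ of this action has index at most $N!$, and centralizes $H^0$.

For $g\in\Gamma_1$, choose a lift $\tilde g\in GL(W)$. Then $H^0$ acts on the line $k\tilde g\subset A$ by a character $\chi_g$, and $g\mapsto\chi_g$ is a homomorphism. Its kernel $\Gamma_0$ is normal in $\Gamma$, and $\Gamma_1/\Gamma_0$ is a $p$-group.

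By $(*)$, the elements $\tilde g$ with $g\in\Gamma_0$ are linearly independent, so they span a twisted group algebra $C$ of $\Gamma_0$. The radical of $C$ is fixed pointwise by $H^0$ and normalized by $\Gamma$, so is $H$-stable. Since it is nilpotent and $W$ is simple, it vanishes.

It follows that $p$ does not divide $|\Gamma_0|$. Indeed, suppose that $P\subset\Gamma_0$ has order $p$. The cocycle is trivial on $P$, so $kP\subset C$, and $C$ is free over $kP$. As $C$ is semisimple, $C\otimes_{kP}k$ is projective over $C$, hence over $kP$. But it has the trivial $kP$-module as a direct summand, which is absurd.

Thus $\Gamma_1$ is $p$-solvable. Its largest normal $p$-subgroup is normal in $H$, so its fixed vectors in a simple submodule of $V$ form a nonzero submodule. This subgroup is therefore trivial. Now by Theorem B of Hall and Higman \cite{hhi}, in a $p$-solvable linear group in characteristic $p$ with no nontrivial normal $p$-subgroup, an element of order $p$ has minimal polynomial of degree at least $p-1$. Since $p-1>N$, the order of $\Gamma_1$ is prime to $p$.

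So $V$, as a representation of $\Gamma_1$, lifts to characteristic zero. By Jordan's theorem, $\Gamma_1$ has an abelian subgroup $\Gamma_2$ of index bounded in terms of $N$. Then $H^0\times\Gamma_2$ is diagonalizable, of index bounded by a constant $j_N$. Any simple $H$-module is a quotient of a module induced from a character of this subgroup, and the result follows.
\end{proof}

It remains to reduce a complex twist modulo $p$. We call \emph{words} the tensor products of copies of $V$ and $V^*$. Given a fiber functor $F$ on $\Rep GL_N$, we fix bases of $F(V),F(V^*)$, and use the tensor structure to obtain bases of $F(X)$ for all words $X$. Then the $R_{X,Y}$ become matrices. The extension from tilting modules in the next proof follows the theory of abelian envelopes \cite{cou}.

\begin{proposition}
Let $F$ be a dimension-preserving fiber functor on $\Rep GL_N(\mathbb C)$. For any large enough finitely generated subring $\Lambda\subset\mathbb C$, and any residue field $k_0$ of $\Lambda$ at a maximal ideal, there is a dimension-preserving fiber functor on $\Rep GL_{N,k_0}$ whose matrices $R_{X,Y}$, for $X,Y$ words, are the reductions of those of $F$.
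\end{proposition}

\begin{proof}
By \cite{dcp}, the spaces of $GL_N$-morphisms between words over $\mathbb Z$ are generated by the flips, evaluations and coevaluations, and their formation commutes with base change. We ask that $\Lambda$ contain $1/N!$ and the entries of the images under $F$ of these finitely many generators. Then $F$ restricts to a monoidal functor from the words over $\mathbb Z$ to the free $\Lambda$-modules. By reduction, we get a linear monoidal functor $F_0$ on the words over $k_0$.

The field $k_0$ has characteristic $p>N$. So the direct summands of sums of words are exactly the tilting modules \cite[II.E]{jan}, and $F_0$ extends to them. The bounded homotopy category of tilting modules is monoidally equivalent to $D^b(\Rep GL_{N,k_0})$, see \cite{bbm}. Thus $F_0$ extends to a triangulated monoidal functor
$$\widetilde F:D^b(\Rep GL_{N,k_0})\to D^b(\operatorname{Vec}_{k_0}).$$

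The Euler characteristic of $\widetilde F$ is a ring homomorphism on the Grothendieck ring, which is generated by the $\wedge^iV$ and $\det^{-1}$. The antisymmetrizers are idempotents defined over $\Lambda$, so their ranks are unchanged by reduction. Hence the Euler characteristic of $\widetilde F(M)$ is $\dim M$, for any module $M$.

Let $St_r$ be the Steinberg module, of highest weight $(p^r-1)(N-1,\ldots,1,0)$. It is tilting, and for any $M$ the module $M\otimes St_r$ is tilting when $r$ is large. Indeed, by the tensor identity and Kempf's vanishing theorem, both this module and its dual have good filtrations. Therefore
$$\widetilde F(M)\otimes F_0(St_r)\simeq F_0(M\otimes St_r)$$
has cohomology only in degree 0. Since $F_0(St_r)\neq0$, the same holds for $\widetilde F(M)$. So $M\mapsto H^0\widetilde F(M)$ is exact, monoidal and dimension-preserving, and it extends $F_0$.
\end{proof}

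We can now put these results together.

\begin{proof}[Proof of Theorem 2 (1)]
Let $H\subset GL_N(\mathbb C)$ be reductive, with a minimal twist, which we regard as a twist of $GL_N$. Suppose that $H^0$ is not a torus. Then $H$ has irreducible representations of arbitrarily large dimension, so some word $X$ has a simple $H$-summand of dimension $d>j_N$.

By Lemma 2, the algebras $\mathcal A(V)$ and $\mathcal A(X)$ are semisimple, and the second one has a block $M_d(\mathbb C)$. Choose bases in which they are in standard block form. Each is generated by finitely many slices of $R$-matrices between words. We take $\Lambda$ as in Proposition 3, and containing:

-- the entries of the two changes of basis and of their inverses;

-- the coefficients of polynomials expressing the matrix units of the two algebras in terms of their generators;

-- the inverses of the primes $p\leq p_N$.

Any residue field $k_0$ of $\Lambda$ at a maximal ideal is finite, of characteristic $p>p_N$. For the twist over $k_0$ given by Proposition 3, the algebras $\mathcal A(V)$ and $\mathcal A(X)$ have the same block form as over $\mathbb C$. Its support $H'$ over $\bar k_0$ is finite, by Proposition 1. By Lemma 2, $H'$ has a minimal twist, $V$ is a semisimple $H'$-module, and $H'$ has a simple module of dimension $d$. This contradicts Proposition 2.
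\end{proof}

\begin{proof}[Proof of Theorem 2 (2)]
Let $F$ be a unitary fiber functor. It cannot increase the intrinsic dimension, so $\dim F(X)\leq\dim X$. By Lemma 1, applied to the complexification of $K$, we have equality. Thus $F$ is given by a unitary twist $J$. By Lemma 2 we may assume that $J$ is a minimal twist of a closed subgroup $H$, and by part (1), $T=H^0$ is a torus. Let $m=|H/T|$.

The $*$-algebra $A$ is simple and of countable dimension, so its center is $\mathbb C$. The action of $T$ gives a grading $A=\bigoplus_{\mu\in\widehat T}A_\mu$, which is strong by the Galois property. Here $A_0$ is a finite dimensional $C^*$-algebra. Since $A^H=\mathbb C$, the group $H$ permutes its blocks transitively, so they all have the same size. Each invertible bimodule $A_\mu$ is therefore of the form $A_0w_\mu$, with $w_\mu$ unitary.

Conjugation by the $w_\mu$ defines an action of $\widehat T$ on the set of blocks. Its kernel $Q$ is an $H$-invariant subgroup of finite index. For $\mu\in Q$ we can choose $w_\mu$ commuting with $A_0$, and it is then unique up to a unitary in the center $Z(A_0)$. So for $\mu,\nu\in Q$, the element
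$$\beta(\mu,\nu)=w_\mu w_\nu w_\mu^*w_\nu^*\in Z(A_0)$$
does not depend on any choice. It is thus fixed by conjugation by every $w_\lambda$, hence is central in $A$, hence is a scalar. It follows that $\beta$ is an $H$-invariant alternating bicharacter of $Q$.

Write $\beta=e^{2\pi i\gamma}$, with $\gamma$ a real alternating form, and let $-r$ be the average of $\gamma$ over $H/T$. By invariance of $\beta$, the form $m(\gamma+r)$ is integral on $Q$. Since $r$ is $H$-invariant, $J_r$ defines a monoidal autoequivalence of $\Rep H$, and $J'=J_r^{-1}J$ is a twist of $H$.

The algebra $A'$ of $J'$ is obtained from $A$ by multiplying the product on $A_\mu\times A_\nu$ by $e^{i\pi r(\mu,\nu)}$. In $A'$ the elements $w_\mu$ with $\mu\in mQ$ therefore commute. Together with $Z(A_0)$, they generate a commutative subalgebra over which $A'$ is a finitely generated module. So $A'$ satisfies a polynomial identity.

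Let $\Gamma\subset H$ be the support of $J'$. The twisted algebra of $\Gamma$ is a quotient of $A'$, and is simple by Lemma 3. By Kaplansky's theorem it is finite dimensional over its center, which is $\mathbb C$. Thus $\Gamma$ is finite, and $J'$ is equivalent to a twist $J_\Gamma$. Composing with the autoequivalence, we see that $J$ is equivalent to $J_rJ_\Gamma$. This twist is elementary, because $\Gamma\subset H$.
\end{proof}

\begin{proof}[Proof of Theorem 1]
Let $J$ be an admissible twist of $U(N)$. The operator $R_{\det,V}$ intertwines $Du$ and $uD$, so $D$ is central in $\cO(U(N)_J)$. Multiplication by $D$ permutes freely the coefficient spaces of the irreducible representations, and the relation $D=1$ identifies the spaces in each orbit. So $SU(N)_J$ is of type $SU(N)$. The quantum groups in (1) are of type $SU(N)$ by \cite{nya}.

Conversely, let $G$ be of type $SU(N)$, and let $e_i$ be the dimension of the representation corresponding to $\wedge^iV$. By the Jacobi--Trudi formula for skew Schur functions, all the minors of the matrix $(e_{j-i})$ are dimensions of representations, so are nonnegative. By \cite{asw} we have $\sum e_it^i=\prod_{i=1}^N(1+x_it)$, with $x_i>0$. Since $\prod x_i=1$ and $\sum x_i=n$, we get $n\geq N$, with equality only if all the $x_i$ are 1. So when $n=N$ all the dimensions are the classical ones. If $q<1$, we conclude by \cite{nya}.

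Assume now $q=1$. The 3-cocycle on $\mathbb Z/N$ becomes a coboundary on $\mathbb Z$, which is the grading group of $\Rep U(N)$. Hence restriction gives a unitary tensor functor $\Rep U(N)\to\Rep G$, inducing on the fusion semirings the restriction map from $U(N)$ to $SU(N)$. Its composition with the fiber functor of $G$ is given by an elementary twist $J$, by Theorem 2.

We obtain a surjection $\cO(U(N)_J)\to\cO(G)$, mapping $D$ to 1. Thus $R_{\det,V}$ is a self-intertwiner of an irreducible representation of $G$, and $J$ is admissible. The induced map $\cO(SU(N)_J)\to\cO(G)$ is bijective on the classes of irreducible representations, so it is an isomorphism.
\end{proof}

{\bf Remarks.} (1) The list in Theorem 1 has repetitions. Any subgroup of central type $\Gamma\subset SU(N)$ gives an admissible twist, with $r=0$, and we make no attempt to enumerate these finite groups.

(2) The unitary fiber functors on $\Rep K$ correspond to the ergodic actions of $K$ of full multiplicity, and such an action is induced from the support \cite{wa2}. So a compact Lie group with nonabelian identity component has no ergodic action of full multiplicity on a factor. Our method says nothing about smaller multiplicities.

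\medskip

{\bf The case $n>N$.} One would like to have a list for all $n$, as in \cite{ban} for $N=2$. We do not obtain such a list for $N\geq3$. We show instead that already for $N=3$ it must include new objects, coming from the problem of equiangular lines.

Let $b\in\mathbb Z/n$ satisfy $1+b+b^2=0$. Let $E=\ell^2(\mathbb Z/n)$, and let $f\in E$ be a unit vector with $f(bt)=f(t)$ for all $t$. We set
$$\xi=\sum_{x,t}f(t)\,e_x\otimes e_{x+t}\otimes e_{x+t+bt}.$$
Let $G_f$ be the universal compact quantum group such that $u$ and $\bar u$ are unitary and $u^{\otimes3}$ fixes $\xi$. It is of Kac type. For $n=3$, $b=1$ and $f=(0,1,-1)/\sqrt2$, the tensor $\xi$ is the determinant.

The vector $f$ is called \emph{fiducial} if its $n^2$ translates under the Heisenberg group are equiangular \cite{zau}, \cite{app}. This means that the numbers
$$c(s,\chi)=\sum_t\overline{f(t)}f(t+s)\chi(t),\qquad s\in\mathbb Z/n,\quad\chi\in\widehat{\mathbb Z/n},$$
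satisfy $|c(s,\chi)|^2=1/(n+1)$ for all $(s,\chi)\neq(0,1)$.

\begin{theorem}
The quantum group $G_f$ is of type $SU(3)$ if and only if $f$ is fiducial. In this case it is monoidally equivalent to $SU_q(3)$, with $q+q^{-1}=\sqrt{n+1}$. In particular, there is a $7\times7$ compact quantum group of Kac type with the fusion rules of $SU(3)$.
\end{theorem}

\begin{proof}
The coefficient $\xi_{xyz}$ is $f(t)$ when $(y-x,z-y,x-z)=(t,bt,b^2t)$, and is 0 otherwise. So $\xi$ is invariant under cyclic permutations, and the map $\iota:\bar E\to E\otimes E$ given by $\iota(\bar e_z)=\sum\xi_{xyz}\,e_x\otimes e_y$ is an isometric intertwiner. Consider the intertwiner $M=(\iota^*\otimes1)(1\otimes\iota)$, from $E\otimes\bar E$ to $\bar E\otimes E$. Substituting the formula for $\xi$, we find
$$M(e_x\otimes\bar e_{x-s})=\sum_t\overline{f(t)}f(t+s)\;\bar e_{x-b^2t}\otimes e_{x-b^2t+bs}.$$
For each $s$ this is a convolution operator in $x$. So the eigenvalues of $M^*M$ are the numbers $|c(s,\chi)|^2$, and their sum is $n$, by Parseval's formula. The eigenvalue $|c(0,1)|^2=1$ corresponds to $\eta=\sum e_x\otimes\bar e_x$.

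If $G_f$ is of type $SU(3)$, then $\eta^\perp$ is irreducible. The other $n^2-1$ eigenvalues are then equal, so they are $1/(n+1)$, and $f$ is fiducial.

Conversely, if $f$ is fiducial, we have
$$\|\eta\|^2=n,\qquad\iota^*\iota=1,\qquad(n+1)M^*M=1+\eta\eta^*.$$
We use here Kuperberg's presentation \cite{kup}, valid for all $q>0$ by \cite{eli}. The category of words of $\Rep SU_q(3)$ is the pivotal category generated by two cyclically invariant trivalent vertices, a source and a sink, with three relations. After a change of sign of one vertex, these are: a loop equals $q^2+1+q^{-2}$, a bigon equals $q+q^{-1}$ times a strand, and a square equals the sum of its two planar resolutions.

With $(n+1)^{1/4}\xi$ and its adjoint as vertices, these are exactly our three identities. So we get a monoidal $*$-functor from the words of $\Rep SU_q(3)$ to those of $\Rep G_f$. It is full by Tannaka--Krein duality \cite{wo2}. It is faithful because a semisimple rigid category with simple unit has no nonzero proper tensor ideal. Thus it extends to an equivalence.

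For $n=7$ and $b=2$ there is a known real fiducial vector \cite{app}, which is checked as follows. Put $a=1-\sqrt2$ and $m=a^2=1+2a$, so that $m^2=6m-1$. Let $y,z$ be the roots of $X^2-X+m$, which are real, and let $g=(a,y,y,z,y,z,z)$. Then $g(2t)=g(t)$. By Fourier transform, $g/\|g\|$ is fiducial if and only if
$$\Phi(s,l):=\sum_tg(t)g(t+s)g(t+l)g(t+s+l)=\frac{\|g\|^4}{8}(\delta_{s0}+\delta_{l0}).$$
Now $\Phi$ is symmetric, even in each variable, and invariant under $(s,l)\mapsto(2s,2l)$. Also $\sum_l\Phi(0,l)=\|g\|^4$. So there are only three values to check, and with $\|g\|^2=3-5m$ we have:
\begin{align*}
\Phi(1,2)&=m(2a+1-m)=0,\\
\Phi(1,1)&=a(1-3m)+m(1+m)=0,\\
\Phi(0,1)&=1-3m+3m^2=(3-5m)^2/8.\qedhere
\end{align*}
\end{proof}

{\bf Remarks.} (1) Arano \cite{ara} showed that a unitary fiber functor on $\Rep SU_q(3)$ has either $n\leq q+1+q^{-1}$ or $n=q^2+1+q^{-2}$. Theorem 3 shows that the second alternative does occur with $q\neq1$. By the results of \cite{ara}, the dual of $G_f$ then has property (T). An example of a similar nature in type $B_2$ comes from the Higman--Sims graph \cite{ku2}.

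(2) Zauner's conjecture, in the form which includes the symmetry of order three \cite{zau}, \cite{app}, provides a fiducial vector $f$ as above for every prime $n\equiv1\pmod3$. The existence of fiducial vectors in all dimensions has recently been announced by Radchenko and Wheeler, as reported in \cite{var}. We have not verified that their vectors have the required symmetry, and nothing above depends on this.

\end{document}
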